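# Feller's classification of diffusions in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Feller–Itô–McKean classification of one-dimensional diffusions to the plane. Every continuous strong Markov process that reaches the boundary of a disk has a canonical scale map, which sends it to a time change of a Feller martingale. These martingales are in bijection with an explicit compact convex set of matrix-valued measures. No symmetry, ellipticity or differentiability is assumed. The scale is a homeomorphism when the process is locally irreducible and its exit laws are continuous. Symmetric diffusions correspond to convex functions. As an application, we give complete invariants for the recurrent planar diffusion extensions of Brownian motion on an arbitrary plane domain.

## 1. Introduction

On an interval, every nonsingular diffusion has a scale function that turns it into a time-changed Brownian motion [Fe, IM]. This classification underlies the complete one-dimensional solution of the *boundary problem*: find all continuations of a diffusion beyond its lifetime.

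Chen and Fukushima [CF1] found an equally complete list of symmetric continuations for time-changed reflecting Brownian motion on a domain with finitely many Liouville branches. They stressed the analogy with dimension one. For a general boundary, the known description [Fu, CF2] requires symmetry and is given in terms of another unknown Dirichlet form. Behind this lies a basic obstacle: diffusions themselves have not been classified beyond dimension one. We classify them in dimension two.

The closest previous results are the following.

* **Harmonic coordinates** are known for Brownian motion (Radó–Kneser–Choquet, see [Du]), uniformly elliptic operators [AN, BMN], and a class of planar Itô diffusions [Ke]. They are also known for planar graphs [Tu] and the Sierpiński gasket [Ki].
* **Uniqueness in law** holds for planar martingale problems with measurable uniformly elliptic coefficients [Kr]. Lowther [Lo] proved compactness and uniqueness theorems without ellipticity for real-valued, time-inhomogeneous martingale diffusions. For higher dimensions, [PRS] gives mimicking results after regularization, and counterexamples to uniqueness given the marginals.
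* **Convex potentials** describe the limits of harmonic functions on Tutte embeddings when the limiting potential is uniformly convex [BCLR].
* **Nonsymmetric boundary behaviour** of planar Brownian motion has been described for periodic extensions on a half-plane [Mo] and for oblique reflection in simply connected domains [BCMR].

To my knowledge, Theorems A–E below are new.

### Setting

Let $\mathbb D\subset\mathbb R^2=\mathbb C$ be the open unit disk and $\mathbb T=\partial\mathbb D$. Let $S$ be a Borel set with $\mathbb T\subset S\subset\overline{\mathbb D}$.

A **diffusion** on $S$ is a Borel family $(P_x)_{x\in S}$ of laws of a continuous, $S$-valued, time-homogeneous strong Markov process $X$. We require that $X$ reaches $\mathbb T$ at an almost surely finite time $\tau$ and stops there. Filtrations are right-continuous and completed. A diffusion on any surface, stopped on leaving a coordinate disk, is of this form provided it does leave.

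Let $\omega_x$ be the law of $X_\tau$ under $P_x$. The **scale** of $X$ is
$$F(x)=E_x[X_\tau].$$
We shall see that $F(X)$ is a continuous martingale. Write $F(X_t)=Z_{C_t}$, where $C$ is the trace of its quadratic variation. Then $Z$ is a **unit-speed martingale**: a continuous martingale in $\overline{\mathbb D}$ with $\operatorname{tr}\langle Z\rangle_t=t\wedge\tau$, where $\tau$ now denotes its own hitting time of $\mathbb T$.

Let $\mathfrak M$ be the set of diffusions $Q=(Q_p)$ on $\overline{\mathbb D}$ that are unit-speed martingales.

**Theorem A (scale).** *For every diffusion $X$ there is $Q\in\mathfrak M$ such that, for every $x\in S$, the law of $Z$ under $P_x$ is $Q_{F(x)}$. Every member of $\mathfrak M$ is a Feller process. Moreover, for $g\in C^2(\overline{\mathbb D})$,*
$$|\omega_x(g)-\omega_y(g)|\le\big(\|\nabla g\|_\infty+4\|D^2g\|_\infty\big)\,|F(x)-F(y)|.$$

In particular, two exit laws of the same diffusion are equal as soon as their means are equal.

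In dimension one, the analogue of $\mathfrak M$ contains only Brownian motion. To describe $\mathfrak M$, fix a probability measure $\mu$ on $\overline{\mathbb D}$. Let $\mathcal A(\mu)$ be the set of finite measures $A$ on $\overline{\mathbb D}$, with values in the positive semidefinite $2\times2$ matrices, such that for some probability measure $\nu$ on $\mathbb T$,
$$\tfrac12\int D^2f:dA=\int f\,d\nu-\int f\,d\mu\qquad\text{for all }f\in C^\infty(\mathbb R^2).\tag{1.1}$$
By Itô's formula, $\mathcal A(\mu)$ contains the **occupation matrix**
$$A^Q_\mu(\cdot)=E^Q_\mu\int_0^\tau 1_{\{Z_t\in\,\cdot\,\}}\,d\langle Z\rangle_t .$$

**Theorem B (classification in natural scale).** *If $\mu$ has full support, then $Q\mapsto A^Q_\mu$ is a bijection from $\mathfrak M$ onto $\mathcal A(\mu)$. It is a homeomorphism of compact spaces: $A^{Q^n}_\mu\to A^Q_\mu$ weakly if and only if $Q^n_p\to Q_p$ weakly, uniformly in $p$.*

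Thus every continuous planar martingale run from $\mu$ to $\mathbb T$ has the same occupation matrix as exactly one member of $\mathfrak M$.

Call a diffusion on $\overline{\mathbb D}$ **nonsingular** if $x\mapsto\omega_x$ is weakly continuous and injective. On an interval, this says that the scale function is continuous and strictly increasing. By Theorem A, $X$ is nonsingular exactly when $F$ is continuous and injective. Since $F$ fixes $\mathbb T$, it is then a homeomorphism of $\overline{\mathbb D}$.

**Corollary.** *Fix $\mu$ of full support. Up to time change, nonsingular diffusions on $\overline{\mathbb D}$ are in bijection with pairs $(F,A)$, where $F$ is a homeomorphism of $\overline{\mathbb D}$ fixing $\mathbb T$ pointwise and $A\in\mathcal A(\mu)$.*

Indeed, $X_t=F^{-1}(Z_{C_t})$, and time changes affect neither $F$ nor the law of $Z$. Conversely, $F^{-1}(Z)$ is a diffusion with scale $F$ for every such $F$ and every member of $\mathfrak M$.

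Injectivity follows from a purely topological condition. Call $X$ **locally irreducible** if, for every connected open $U\subset\mathbb D$, it can reach any nonempty open subset of $U$ from any point of $U$ before leaving $U$, with positive probability.

**Theorem C (the scale is a homeomorphism).** *Let $X$ be a locally irreducible diffusion on $\overline{\mathbb D}$.*

1. *If $F$ is continuous on $\overline{\mathbb D}$, then $X$ is nonsingular.*
2. *If $F$ is continuous on $\mathbb D$ and $\omega_x$ has support $\mathbb T$ for all $x\in\mathbb D$, then $F|_{\mathbb D}$ is a homeomorphism onto an open subset of $\mathbb D$.*

**Theorem D (symmetric diffusions).** *Let $(\mathcal E,\mathcal F)$ be a strongly local regular Dirichlet form on $L^2(\mathbb D,m)$ whose process is a nonsingular diffusion killed at $\tau$. The functions $f\circ F$, $f\in C_c^\infty(\mathbb D)$, are dense in the extended Dirichlet space, and*
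$$\mathcal E(f\circ F,f\circ F)=\tfrac12\int\big(f_1^2\,d\varphi_{22}-2f_1f_2\,d\varphi_{12}+f_2^2\,d\varphi_{11}\big).\tag{1.2}$$
*Here subscripts denote derivatives, and $\varphi$ is a convex function on $\mathbb D$ that is not affine on any open set. It is unique up to adding an affine function. Every such $\varphi$ occurs, with every homeomorphism $F$ fixing $\mathbb T$ pointwise.*

Theorem E, on the boundary problem, is stated and proved in Section 8.

Dimension two is essential. In the unit ball of $\mathbb R^3$, run a linear Brownian motion in direction $e_1$ when $x_3>0$ and in direction $e_2$ when $x_3\le0$. This strong Markov martingale is not Feller. Changing its direction on $\{x_3=0\}$ does not change its occupation matrix for uniform $\mu$.

## 2. Winding numbers

Fix a diffusion $X$. For open $B\subset\mathbb D$, put $\tau_B=\inf\{t:F(X_t)\notin B\}$. When $F(x)\in\overline B$, let $\omega_x^B$ be the law of $F(X_{\tau_B})$ under $P_x$.

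**Lemma 2.1.** *$F(X)$ is a continuous martingale. So is $u(X_{t\wedge\tau_B})$, where $u(x)=\omega^B_x(g)$ and $g$ is bounded and Borel.*

*Proof.* By the strong Markov property, $F(X_T)=E[X_\tau\mid\mathcal F_T]$ at every finite stopping time $T$. The process $F(X)$ is predictable, being a Borel function of a continuous adapted process. By the section theorem it is indistinguishable from a càdlàg martingale. A predictable càdlàg martingale is continuous. The same argument applies to $u$. ∎

Call a continuous path $\gamma:[0,1]\to S$ **good** if $F\gamma=F\circ\gamma$ is continuous. Sample paths are good. We will repeatedly use a consequence of optional stopping: a bounded continuous martingale started above $c$ stays above $c$, up to a given finite stopping time, with positive probability.

For $z\notin\gamma$, let $\angle(\gamma,z)$ be the increment of $\arg(\gamma-z)$ along $\gamma$. For disjoint paths $\gamma,\gamma'$, let $\Lambda(\gamma,\gamma')$ be the increment of a continuous branch of $\arg(\gamma(s)-\gamma'(t))$ from $(0,0)$ to $(1,1)$. This is symmetric in the two paths. Suppose $\gamma,\tilde\gamma$ start at the same point and avoid $\gamma'$, which ends at $b$. Then
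$$\Lambda(\tilde\gamma,\gamma')-\Lambda(\gamma,\gamma')=\angle(\gamma^{-1}\tilde\gamma,b),\tag{2.1}$$
where $\gamma^{-1}\tilde\gamma$ is $\gamma$ reversed, followed by $\tilde\gamma$.

Although $F$ is only Borel, it preserves winding numbers.

**Lemma 2.2.** *There is a symmetric real function $\alpha$ on $\{(y,x)\in S^2:F(y)\ne F(x)\}$ with the following property. If $\delta$ is a good path from $y$ to $y'$ and $F(x)\notin F\delta$, then*
$$\angle(F\delta,F(x))-\angle(\delta,x)=\alpha(y',x)-\alpha(y,x).\tag{2.2}$$

*Proof.* Choose a line $L$ strictly separating $F(x)$ and $F(y)$. By Lemma 2.1 there are good paths $\gamma$ from $y$ to $\mathbb T$ and $\gamma'$ from $x$ to $\mathbb T$ whose images under $F$ avoid $L$. Set
$$\alpha(y,x)=\Lambda(\gamma,\gamma')-\Lambda(F\gamma,F\gamma').$$

Let $b=F(b)\in\mathbb T$ be the endpoint of $\gamma'$. Replacing $\gamma$ by another choice $\tilde\gamma$ changes $\alpha$ by
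$$\angle(\gamma^{-1}\tilde\gamma,b)-\angle(F(\gamma^{-1}\tilde\gamma),b).$$
These two paths have the same endpoints and lie in the convex set $\overline{\mathbb D}\setminus\{b\}$, so the change is zero. The same holds for $\gamma'$. Given paths remain valid when $L$ moves slightly, and the set of separating lines is connected. Hence $\alpha$ is independent of all choices.

By subdivision, it suffices to prove (2.2) when a line $L$ strictly separates $F\delta$ from $F(x)$. If $\gamma$ is a valid path from $y'$, then $\delta\gamma$ is a valid path from $y$. We have $\Lambda(\delta\gamma,\gamma')=\angle(\delta,x)+\Lambda(\gamma,\gamma')$. Subtracting the same identity for the images gives (2.2). ∎

Let $B\subset\mathbb D$ be the interior of an ellipse, and let $F(x),F(y)\in B$. A **ray** is a good path whose image under $F$ lies in $B$, except for its final point, which lies on $\partial B$. We call that point of $\partial B$ the **tip**.

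Let $\gamma,\gamma'$ be disjoint rays from $y,x$, with endpoints $a,b$ and distinct tips $F(a),F(b)$. Define
$$\Theta(\gamma,\gamma')=\Lambda(\gamma,\gamma')+\alpha(a,b).$$

**Lemma 2.3 (turning rule).** *Replace one ray by another with the same starting point, so that the rays remain disjoint and the tips distinct. Then $\Theta$ changes by the increment of $\arg(\xi-\xi')$, where $\xi'$ is the fixed tip and $\xi$ moves from the old tip to the new one along $\partial B\setminus\{\xi'\}$. In particular, a counterclockwise move strictly increases $\Theta$, and a clockwise move strictly decreases it.*

*Proof.* By (2.1) and (2.2), replacing $\gamma$ by $\tilde\gamma$ changes $\Theta$ by $\angle(F(\gamma^{-1}\tilde\gamma),\xi')$. This path lies in the convex set $\overline B\setminus\{\xi'\}$, so it can be deformed there to the boundary arc. ∎

## 3. Two sign changes and a Lipschitz estimate

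An *arc* is any connected proper subset of a circle, possibly a single point.

**Proposition 3.1.** *Let $B\subset\mathbb D$ be a disk, $F(x),F(y)\in B$, and $\sigma=\omega^B_y-\omega^B_x$. There is an arc $I$ such that $\sigma\ge0$ on $I$ and $\sigma\le0$ on $\partial B\setminus I$.*

*Proof.* We first show that there are no disjoint arcs $I_1,\dots,I_4$, in counterclockwise order, with
$$\sigma(I_1),\ \sigma(I_3)>0>\sigma(I_2),\ \sigma(I_4).\tag{3.1}$$
Suppose there are, and fix $\xi_k\in I_k$. Consider the functions
$$g=(1-t)1_{I_i}-t1_{I_j},\qquad i\in\{1,3\},\quad j\in\{2,4\},\quad t\in[0,1].$$
They form a closed loop of four segments. For each such $g$, the function $u(z)=\omega_z^B(g)$ satisfies $u(y)>u(x)$. Put $c=(u(x)+u(y))/2$. The sets $I^+=\{g>c\}$ and $I^-=\{g<c\}$ are disjoint arcs containing $I_i$ and $I_j$ respectively.

By Lemma 2.1 there are rays $\gamma$ from $y$ and $\gamma'$ from $x$ with
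$$\inf_\gamma u>c>\sup_{\gamma'}u .$$
They are disjoint, and their tips lie in $I^+$ and $I^-$. For $(\xi,\xi')\in I^+\times I^-$, define $\Theta_g(\xi,\xi')$ as $\Theta(\gamma,\gamma')$ plus the increment of $\arg(\xi-\xi')$ along a path in $I^+\times I^-$ from the pair of tips to $(\xi,\xi')$. By Lemma 2.3, this does not depend on the rays.

When $t$ changes slightly, $u$ changes uniformly little, so the same rays can be used. Since $g$ takes finitely many values, the new arcs $I^\pm$ contain the old ones. Hence $\Theta_g(\xi_i,\xi_j)$ has a constant value $\theta_{ij}$ on the segment indexed by $(i,j)$.

Now compare adjacent segments at their common endpoint. For $g=-1_{I_2}$ we have $I^+=\partial B\setminus I_2$. Within this arc, the move from $\xi_1$ to $\xi_3$ is clockwise. Thus $\theta_{32}<\theta_{12}$. The endpoints $1_{I_3}$, $-1_{I_4}$ and $1_{I_1}$ give in the same way
$$\theta_{34}<\theta_{32},\qquad\theta_{14}<\theta_{34},\qquad\theta_{12}<\theta_{14}.$$
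These four inequalities are contradictory, so (3.1) is impossible.

Assume $\sigma\neq0$, and choose an arc $I$ maximizing $\sigma(I)$. The maximum exists because the one-sided limits of the distribution function of $\sigma$ form a compact set. It is positive, so $\sigma(\partial B\setminus I)<0$. If a subarc $J\subset I$ had $\sigma(J)<0$, maximality would force $I\setminus J$ to consist of two arcs of positive measure. This would give (3.1). Hence $\sigma\ge0$ on $I$. The complementary arc minimizes $\sigma$, so the same argument applies to it. ∎

The next estimate is a counterpart of the classical gradient bound under the three-point condition [GT, Ch. 12].

**Corollary 3.2.** *If $B$ has radius $r$, $F(x),F(y)\in B$ and $g\in C^2(\overline B)$, then*
$$|\omega^B_y(g)-\omega^B_x(g)|\le\big(\|\nabla g\|_\infty+4r\|D^2g\|_\infty\big)|F(y)-F(x)|.$$

*Proof.* Let $\xi,\xi'$ be the endpoints of $I$. Let $\ell$ be the signed distance to the line through them, taken nonnegative on $I$ and nonpositive on its complement. If $\xi=\xi'$, use the tangent line. Since $\sigma$ has mass zero and first moment $F(y)-F(x)$,
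$$\int|\ell|\,d|\sigma|=\int\ell\,d\sigma\le|F(y)-F(x)|.$$
By the mean value theorem, there is an affine function $k$ that equals $g$ at $\xi,\xi'$ and has gradient $\nabla g(\eta)$ for some $\eta\in[\xi,\xi']$. For $z\in\partial B$, integrating from the nearer of $\xi,\xi'$ gives
$$|g(z)-k(z)|\le2\|D^2g\|_\infty|z-\xi||z-\xi'|=4r\|D^2g\|_\infty|\ell(z)|.$$
Now write $\sigma(g)=\sigma(k)+\sigma(g-k)$. ∎

## 4. Compactness and the proof of Theorem A

Let $\mathcal U$ be the set of laws of unit-speed martingales. For such a martingale started at $p\in B=B(c,r)\subset\mathbb D$,
$$E\tau_B=E|Z_{\tau_B}-p|^2=r^2-|p-c|^2.\tag{4.1}$$
The conditional version holds after any stopping time. In particular $E\tau\le1$, and $E(\tau-T)^+\le P(\tau>T)\le1/T$ for $T>0$.

**Lemma 4.1.** *$\mathcal U$ is weakly compact, and the occupation matrix is weakly continuous on $\mathcal U$.*

*Proof.* The pairs $(Z,\tau)$ are tight by Kolmogorov's criterion. In a limit $(Z,\zeta)$, both $Z$ and $|Z_t|^2-t\wedge\zeta$ are martingales, and $Z_\zeta\in\mathbb T$. A martingale in $\overline{\mathbb D}$ is constant after it hits $\mathbb T$. Hence $\zeta=\tau$.

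For Lipschitz $f$, approximate $E\int f(Z)\,d\langle Z\rangle$ by
$$E\sum_{kh<T}f(Z_{kh})\,(Z_{(k+1)h}-Z_{kh})^{\otimes2}.$$
This expression is weakly continuous. For $h\le1\le T$, the error is $O(T\sqrt h+1/T)$ uniformly on $\mathcal U$. ∎

**Lemma 4.2.**

1. *The law of $Z$ under $P_x$ is a uniformly continuous function of $F(x)$, with a modulus independent of the diffusion.*
2. *Let $Q,Q'\in\mathfrak M$, and let $K$ be a closed set that $Q$ does not leave. Suppose their exit laws from every disk $B\Subset\mathbb D$ agree at starting points in $B\cap K$. Then $Q_p=Q'_p$ for $p\in K$.*

*Proof.* We recover the path from a walk on circles. Fix $\delta\in(0,\frac12)$ and put $r(p)=\delta(1-|p|)$. Let $T_0=0$ and $p_k=Z_{T_k}$, where $T_{k+1}$ is the first time $t\ge T_k$ with $|Z_t-p_k|=r(p_k)$.

By (4.1), $T_{k+1}-T_k$ has conditional mean $r(p_k)^2$ and conditional second moment at most $2r(p_k)^4$. Doob's inequality gives
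$$E\sup_k\Big(T_k-\sum_{j<k}r(p_j)^2\Big)^2\le8\delta^2.$$
The numbers $e_k=E(\tau-T_k)=E(1-|p_k|^2)$ satisfy $e_k-e_{k+1}\ge\delta^2e_k^2/4$. Hence $e_N\le4\delta$ for $N=\lceil\delta^{-3}\rceil$.

Let $\hat Z$ be the polygonal path that visits $p_k$ at time $\sum_{j<k}(r(p_j)^2+\delta/N)$, for $k\le N$, and then stays constant. It is a fixed continuous function of $(p_0,\dots,p_N)\in\overline{\mathbb D}^{N+1}$. The two estimates and tightness show that $\hat Z-Z\to0$ locally uniformly in probability as $\delta\to0$, uniformly on $\mathcal U$. This proves (2), because the two walks have the same law.

For (1), it remains to treat the law of $(p_0,\dots,p_N)$ for fixed $\delta$. Consider one step from $x$ and from $y$. Put $p=F(x)$ and $\eta=|F(x)-F(y)|$.

If $1-|p|\le4\eta$, both steps end within $4\eta$ of $p$. Otherwise the disk $B=B(p,r(p)+2\eta)$ lies in $\mathbb D$ and contains the disks of both steps. By (4.1), under either starting point the exit point from $B$ differs from $p_1$ by $O(\eta)$ in mean square.

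Apply Corollary 3.2 in $B$, after smoothing the test function. It follows that for continuous $g$, the quantity $E_xg(p_1)$ is a uniformly continuous function of $F(x)$. Its modulus depends only on the modulus of $g$. Now integrate out $p_N,p_{N-1},\dots$ in turn, using the strong Markov property of $X$. At each stage, extend the resulting function from $F(S)$ to $\overline{\mathbb D}$ with the same concave modulus. This proves (1). ∎

*Proof of Theorem A.* By Lemmas 4.1 and 4.2, the law of $Z$ defines a continuous map $p\mapsto Q_p\in\mathcal U$ on $K=\overline{F(S)}$. These laws are carried by paths in $K$.

Let $H_1,H_2$ be bounded continuous path functionals, with $H_1$ depending only on $[0,t]$. For $p\in F(S)$, the strong Markov property of $X$ at $\inf\{s:C_s\ge t\}\wedge\tau$ gives
$$Q_p[H_1\cdot H_2(Z_{t+\cdot})]=Q_p\big[H_1\cdot Q_{Z_t}[H_2]\big].\tag{4.2}$$
Both sides are continuous in $p$, so (4.2) holds on $K$. We obtain a Feller process on $K$, which is therefore strong Markov.

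From $p\notin K$, run planar Brownian motion at unit speed until it hits $K$, and then follow $Q$. Since $K$ is closed and is never left, the resulting family is strong Markov and belongs to $\mathfrak M$.

Lemma 4.2(1), applied to members of $\mathfrak M$, shows that they are all Feller. The estimate in Theorem A is Corollary 3.2 for $Q$ and $B=\mathbb D$, extended to $\mathbb T$ by continuity. ∎

The maps $p\mapsto Q_p$, for $Q\in\mathfrak M$, are equicontinuous. Also (4.2) passes to uniform limits. By the Arzelà–Ascoli theorem, **$\mathfrak M$ is compact** in the topology of Theorem B.

## 5. Proof of Theorem B

In this section $\mu$ is arbitrary until the final paragraph. For $A\in\mathcal A(\mu)$, continuous $f$ and smooth $g$, write
$$[f,g]=\int f\,D^2g:dA .$$
In the plane, this expression is controlled by first derivatives.

**Lemma 5.1.** *There is a finite measure $\lambda$ with compact support such that, for smooth $f,g$,*
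$$|[f,g]|\le\int(|f|+|\nabla f|)\,|\nabla g|\,d\lambda .$$

*Proof.* On $B(0,9)$ define the finite positive measure
$$c(dx)=\int|x_1-y_1|\,dx_1\,\delta_{y_2}(dx_2)\,\mu(dy)+\int(10-|x_1-y_1|)\,dx_1\,\delta_{y_2}(dx_2)\,\nu(dy).$$
Then $\partial_1c$ is a finite signed measure, and $\partial_1^2c=2\mu-2\nu$. By (1.1), the positive semidefinite measure $\tilde A=A+c\,e_1\otimes e_1$ satisfies $\operatorname{div}\operatorname{div}\tilde A=0$.

Let $a$ be a mollification of $\tilde A$ on $B(0,8)$. By the Poincaré lemma, $\operatorname{div}a=(-\partial_2\psi,\partial_1\psi)$ for some function $\psi$. By the same lemma there is a vector field $V$ with
$$DV=\begin{pmatrix}a_{22}&-a_{12}+\psi\\-a_{12}-\psi&a_{11}\end{pmatrix}.$$
The symmetric part of $DV$ is positive semidefinite, so $V$ is monotone.

We use the $L^1$ Korn–Poincaré inequality [Te, Ch. II]: on a ball, after subtracting a constant field and a skew-symmetric linear field, $\|V\|_{L^1}\le C\|DV+DV^T\|_{L^1}$. This subtraction only changes $\psi$ by a constant. So $\|V\|_{L^1(B(0,8))}$ is bounded independently of the mollification.

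By monotonicity, $|V(y)|\ge|V(x)|/2$ whenever $y-x$ makes an angle at most $\pi/3$ with $V(x)$. Hence $V$ is uniformly bounded on $B(0,4)$. The map $x\mapsto x+V(x)$ is injective, as observed by Minty, and its Jacobian is
$$1+\operatorname{tr}a+\det a+\psi^2\ \ge\ \psi^2 .$$
The area formula therefore bounds $\psi$ in $L^2(B(0,4))$.

Taking a weak limit, we get $\operatorname{div}\tilde A=(-\partial_2\psi,\partial_1\psi)$ on $B(0,4)$, with $\psi\in L^2$. Thus, for $f$ supported in $B(0,3)$,
$$[f,g]=-\int\nabla f\cdot dA\,\nabla g+\int\psi\,(\partial_1f\,\partial_2g-\partial_2f\,\partial_1g)\,dx+\int f\,\partial_1g\;d(\partial_1c).$$
For general $f$, multiply by a cutoff equal to $1$ near $\overline{\mathbb D}$. ∎

The next proof is a renormalization argument in the spirit of DiPerna and Lions [DL].

**Proposition 5.2 (uniqueness).** *Let $Q,Q'\in\mathfrak M$ and $A^Q_\mu=A^{Q'}_\mu=A$. For every disk $B\Subset\mathbb D$, their exit laws from $B$ agree at starting points in $B\cap\operatorname{supp}\mu$.*

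*Proof.* Fix a smooth $g$. Let $u(p)=Q_p[g(Z_{\tau_B})]$, and define $u'$ likewise for $Q'$. By Corollary 3.2 and (4.1), both functions are Lipschitz on $\overline B$ and equal $g$ on $\partial B$.

*Step 1: approximation.* Extend $u$ to a bounded Lipschitz function on $\mathbb R^2$. Mollification and Mazur's lemma give smooth $u_n$, bounded in $C^1$, such that $u_n\to u$ uniformly and $\nabla u_n$ is Cauchy in $L^2(\lambda)$. Put $v_n=u-u_n$. If $f_n,g_n$ are smooth and bounded in $C^1$, Lemma 5.1 gives
$$[f_nv_n,g_n]=\lim_{m\to\infty}[f_n(u_m-u_n),g_n]\longrightarrow0\qquad(n\to\infty).\tag{5.1}$$

*Step 2: an equation involving only $A$.* Let $B'\Subset B$ be a concentric disk. We claim that
$$[w_n,u_n]\to0\tag{5.2}$$
whenever the $w_n$ are smooth, bounded in $C^1$, and supported in a fixed compact subset of $B'$.

Work under $Q_\mu$. Let $[s_k,t_k]$ be the successive intervals from an entrance into $\overline{B'}$ to the next exit from $B$. By (4.1), their number has finite mean. Hence
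$$N_t=\sum_k\big(u(Z_{t\wedge t_k})-u(Z_{t\wedge s_k})\big)$$
is a continuous $L^2$-bounded martingale. Put $R^n=N-\int\nabla u_n(Z)\cdot dZ$. Then $\sup_nE\langle R^n\rangle_\infty<\infty$, and on each $[s_k,t_k]$,
$$dv_n(Z)=dR^n-\tfrac12D^2u_n(Z):d\langle Z\rangle .$$
For $f\in C_c^\infty(B')$, Itô's formula gives
$$-\int fv_n^2\,d\mu=\tfrac12[v_n^2,f]-[fv_n,u_n]+2E\!\int(v_n\nabla f)(Z)\cdot d\langle Z,R^n\rangle+E\!\int f(Z)\,d\langle R^n\rangle,\tag{5.3}$$
$$-\int fv_n\,d\mu=\tfrac12[v_n,f]-\tfrac12[f,u_n]+E\!\int\nabla f(Z)\cdot d\langle Z,R^n\rangle.\tag{5.4}$$

In (5.3), take a fixed $f\ge0$ equal to $1$ on the supports of the $w_n$. By (5.1) and the uniform convergence $v_n\to0$, we get $E\int f(Z)\,d\langle R^n\rangle\to0$. Then take $f=w_n$ in (5.4). Its last term tends to zero by the Kunita–Watanabe inequality, and $[v_n,w_n]\to0$ by (5.1). This proves (5.2).

*Step 3: comparison.* Construct $u'_n$ in the same way. Since $Q'$ has the same $A$, (5.2) holds for $u_n'$ too. Put $d=u-u'$ and $d_n=u_n-u'_n$.

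Let $\beta\ge0$ be smooth and convex, with zero set $[-\kappa,\kappa]$ for some $\kappa>0$. Since $d=0$ on $\partial B$, for large $n$ the functions $\beta(d_n)1_B$ and $w_n=\beta'(d_n)1_B$ are smooth and supported in a fixed compact subset of $B$. By (1.1), convexity and (5.2),
$$-\int_B\beta(d_n)\,d\mu=\tfrac12\int_BD^2\beta(d_n):dA\ \ge\ \tfrac12[w_n,d_n]\longrightarrow0 .$$
Hence $|d|\le\kappa$ $\mu$-almost everywhere in $B$. As $\kappa$ is arbitrary and $d$ is continuous, $d=0$ on $B\cap\operatorname{supp}\mu$. ∎

**Remark 5.3.** Suppose that on $B$ the measure $A$ is a scalar measure times a matrix field $a$ that is smooth and positive definite near $\overline B$. In Step 3 we may take for every $u'_n$ the smooth solution of $a:D^2u'=0$ with boundary values $g$. It satisfies (5.2) trivially. So on $B\cap\operatorname{supp}\mu$, the exit laws of $Q$ from $B$ are those of the operator $a:D^2$.

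**Proposition 5.4 (existence).** *Every $A\in\mathcal A(\mu)$ equals $A^Q_\mu$ for some $Q\in\mathfrak M$.*

*Proof.* Let $\eta_\varepsilon$ be a mollifier supported in $B(0,\varepsilon)$, and let $\Omega=B(0,1+2\varepsilon)$. Solve $\frac12\Delta k=-\nu*\eta_\varepsilon$ in $\Omega$ with $k=0$ on $\partial\Omega$. Then $k>0$ in $\Omega$, and
$$\int_\Omega k\,dx=\tfrac12\int\big((1+2\varepsilon)^2-|x|^2\big)\,(\nu*\eta_\varepsilon)(dx)=O(\varepsilon).$$

Put $A_\varepsilon=A*\eta_\varepsilon+k\,\mathrm{Id}$. It vanishes on $\partial\Omega$ and satisfies $\frac12\operatorname{div}\operatorname{div}A_\varepsilon=-\mu*\eta_\varepsilon$ in $\Omega$. Write $A_\varepsilon=\rho a$ with $\operatorname{tr}a=1$. The field $a$ equals $\mathrm{Id}/2$ near $\partial\Omega$, so it is smooth and uniformly elliptic on $\overline\Omega$.

For smooth $f$, solve $\frac12a:D^2w=-f$ with $w=0$ on $\partial\Omega$. Two integrations by parts give
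$$\int f\rho\,dx=\int w\,d(\mu*\eta_\varepsilon).$$
So the diffusion with generator $\frac12a:D^2$, started from $\mu*\eta_\varepsilon$ and stopped on $\partial\Omega$, has occupation matrix $A_\varepsilon\,dx$.

Rescale $\Omega$ to $\mathbb D$. We obtain members of $\mathfrak M$ and initial laws converging to $\mu$ whose occupation matrices converge to $A$. Compactness of $\mathfrak M$ and Lemma 4.1 complete the proof. ∎

When $\mu$ has full support, Proposition 5.2 and Lemma 4.2(2) show that $Q\mapsto A^Q_\mu$ is injective. It is surjective by Proposition 5.4 and continuous by Lemma 4.1. Since $\mathfrak M$ is compact, it is a homeomorphism. This proves Theorem B. ∎

## 6. Proof of Theorem C

Let $Q$ be given by Theorem A. For a line $L$, let $T_L$ be the exit time of $Z$ from $L$, and put
$$J_L=\{p\in L\cap\mathbb D:\ Q_p(T_L>0)>0\}.$$
By Blumenthal's law, this probability is then $1$. Call $x$ a **departure point** if, started at $x$, the process $X$ leaves the fibre $F^{-1}(F(x))$ immediately, almost surely.

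**Lemma 6.1.** *If the fibre over $p\in\mathbb D$ contains two departure points, then $p\in J_L$ for some line $L$.*

*Proof.* Suppose instead that under $Q_p$ the process leaves each line through $p$ immediately. We first find arbitrarily small ellipses with isotropic exit law.

Fix $\varepsilon<1-|p|$. For $w=se^{2i\theta}\in\mathbb C$, with $s\ge0$ and $n=e^{i\theta}$, set
$$M_w=\varepsilon^{-1}(\mathrm{Id}+s\,n\otimes n),\qquad B_w=\{z:|M_w(z-p)|<1\}\subset B(p,\varepsilon).$$
Let $\xi_w=M_w(Z_{\tau_{B_w}}-p)\in\mathbb T$ and $\Psi(w)=Q_p[\xi_w^2]$, using the complex square.

The map $\Psi$ is continuous. Indeed, nearby ellipses lie between the dilates of $B_w$ by factors $1\pm\eta$. By orthogonality of martingale increments, the exit points then differ by $O(\eta)$ in mean square.

As $|w|\to\infty$, we have $\tau_{B_w}\to0$ in probability. Otherwise, along a subsequence on which $n$ converges, $Z$ would stay in a fixed line for a positive time with positive probability. So the component of $\xi_w$ orthogonal to $n$ tends to zero, and $\Psi(w)-w/|w|\to0$. By a degree argument, $\Psi(w)=0$ for some $w$.

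For this $w$, the point $\xi_w$ has mean zero and covariance $\mathrm{Id}/2$. Its distance from any line meeting $\mathbb T$ is at most $2$ and has mean square at least $1/2$. Therefore **any two points carry at most $7/8$ of the exit law from $B_w$.**

Let $x\ne y$ be departure points over $p$, with disjoint neighbourhoods $U_x,U_y$. If $\varepsilon$ is small, then with $P_x$-probability greater than $0.95$ the process stays in $U_x$ until $F(X)$ leaves $B(p,\varepsilon)$. The same holds for $y$. The exit laws from $B_w$ under $P_x$ and $P_y$ coincide by Theorem A. So a set of exit measure at least $0.9$ consists of points that are tips both of a ray from $x$ inside $U_x$ and of a ray from $y$ inside $U_y$.

This set contains three points $\xi_1,\xi_2,\xi_3$, which we list counterclockwise. Choose corresponding rays $\gamma_i\subset U_y$ and $\gamma'_i\subset U_x$. By Lemma 2.3, $\Theta(\gamma_i,\gamma'_j)$ strictly increases at every step of the cycle
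$$(1,3)\to(2,3)\to(2,1)\to(3,1)\to(3,2)\to(1,2)\to(1,3).$$
This is impossible. ∎

*Proof of Theorem C.* In case (1), $\omega_z\to\delta_\xi$ as $z\to\xi\in\mathbb T$, because $F(z)\to\xi$. Local irreducibility then gives full support to every $\omega_x$ with $x\in\mathbb D$. So it suffices to prove (2).

Full support implies $F(\mathbb D)\subset\mathbb D$. Since $F(X)$ is continuous and ends at $X_\tau$, it also implies that $F(\mathbb D)$ lies in no line. We need two observations.

*(a) If $K=F^{-1}(p)$ has at least two points, then $p\in J_L$ for some $L$.*

The set $K$ is a relatively closed proper subset of $\mathbb D$. Its relative boundary has at least two points, since a punctured disk is connected. Take disjoint small balls around two of them. By local irreducibility, from either centre $X$ leaves $K$ before leaving the ball with positive probability. By the strong Markov property, the point where it leaves $K$ is almost surely a departure point. Lemma 6.1 applies.

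*(b) $J_L$ is open in $L$, and $F^{-1}(J_L)$ is open in $\mathbb D$.*

Started at $q\in J_L$, the process $Z$ is a linear Brownian motion until $T_L\wedge\tau>0$. With positive probability it covers some fixed interval around $q$ strictly before that time. By the strong Markov property, this interval lies in $J_L$.

The strong Markov property also gives $Z_{T_L}\notin J_L$ almost surely on $\{T_L<\infty\}$. If $F(z)\in J_L$, choose a ball $U\ni z$ such that $\overline{F(U)}\cap L\subset J_L$. Started at $z$, the process $F(X)$ cannot leave $L$ while $X$ is in $U$. Local irreducibility and continuity of $F$ now give $F(U)\subset J_L$.

Suppose that some fibre has two points. By (a), there is a component $J$ of some $J_L$ for which $O=F^{-1}(J)$ is nonempty. By (b), $O$ is open. Its relative boundary in $\mathbb D$ is infinite, since otherwise $O$ would be dense and $F(\mathbb D)\subset L$.

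The map $F$ sends this boundary into the two endpoints of $J$. So some endpoint $q\in\mathbb D$ is the image of at least two boundary points. By (a), $q\in J_{L'}$ for some line $L'$. By (b), $F^{-1}(J_{L'})$ is open, so it meets $O$. Thus $L'$ contains both $q$ and a point of $J$, which forces $L'=L$. But an endpoint of a component of the open set $J_L$ cannot belong to $J_L$.

Hence $F$ is injective on $\mathbb D$. Invariance of domain completes the proof. ∎

## 7. Proof of Theorem D

We use standard Dirichlet form theory from [CF2]. We also use Chen's theorem [C]: for a strongly local regular form, a bounded function that is harmonic in the probabilistic sense belongs to $\mathcal F_{\rm loc}$ and is $\mathcal E$-orthogonal to $\mathcal F\cap C_c$. Transporting by $F$, we may assume $F=\mathrm{id}$.

*Construction from $\varphi$.* Let $\Gamma$ be the cofactor matrix of the measure $D^2\varphi$, and put $m_0=\operatorname{tr}\Gamma=\Delta\varphi$. This is a Radon measure of full support. Write $\Gamma=a\,m_0$. Since $\operatorname{div}\Gamma=0$, the form (1.2) satisfies
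$$\mathcal E(f,g)=-\tfrac12\int g\;a:D^2f\,dm_0,\qquad f,g\in C_c^\infty(\mathbb D).$$
It is therefore closable on $L^2(m_0)$. Its closure $(\mathcal E,\mathcal F')$ is a strongly local regular Dirichlet form.

Outside a Borel properly exceptional set, its process solves the martingale problem for $\frac12a:D^2$ and has no killing inside $\mathbb D$. Since $\operatorname{tr}a=1$, it is a unit-speed martingale up to its lifetime. The lifetime is thus finite, and the process converges there to a point of $\mathbb T$. By Theorem A, the stopped process is the restriction of some $Q'\in\mathfrak M$. So every $\varphi$ occurs.

*Recovering $\varphi$.* Now let $(\mathcal E,\mathcal F)$ be given. By Chen's theorem, the coordinate functions lie in $\mathcal F_{\rm loc}$. Let $\Gamma$ be their matrix of mutual energy measures. The chain rule gives $C_c^\infty(\mathbb D)\subset\mathcal F$ and
$$\mathcal E(f,f)=\tfrac12\int\nabla f\cdot d\Gamma\,\nabla f.$$
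Harmonicity of the coordinates gives $\operatorname{div}\Gamma=0$. Two applications of the Poincaré lemma give $\Gamma=\operatorname{cof}D^2\varphi$, as in the Maxwell–Cremona correspondence. The function $\varphi$ is convex because $\Gamma\ge0$. It is determined by $\Gamma$, and hence by $\mathcal E$, up to an affine function.

A continuous strong Markov process leaves immediately every point that is not a trap. So the clock $C$ is strictly increasing before $\tau$. Its Revuz measure $m_0=\Delta\varphi$ therefore has full quasi-support, and $\varphi$ is not affine on any open set. Time change by $C$ preserves the extended Dirichlet space [CF2, Cor. 5.2.12]. We may thus assume that $m=m_0$ and that the process is some $Q\in\mathfrak M$. Then $\mathcal F'\subset\mathcal F$.

*Density.* Take $f\in C_c^\infty(\mathbb D)$ and a disk $B\Subset\mathbb D$. Put $u(p)=Q_p[f(Z_{\tau_B})]$ and $u'(p)=Q'_p[f(Z_{\tau_B})]$. By Corollary 3.2, these functions are Lipschitz with compact support. Their mollifications have bounded energy, so both belong to $\mathcal F'$.

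The difference $d=u-u'$ vanishes outside $B$. Harmonic replacement in $B$ is $\mathcal E$-orthogonal to functions vanishing outside $B$. Applied in $\mathcal F$, this gives $\mathcal E(u,d)=0$. Applied in $\mathcal F'$, it gives $\mathcal E(u',d)=0$. So $\mathcal E(d,d)=0$, and $d=0$ by transience and continuity.

Lemma 4.2(2) gives $Q=Q'$, and hence $\mathcal F=\mathcal F'$. ∎

## 8. The boundary problem for plane domains

Let $D$ be any domain in the Riemann sphere. Let $W$ be Brownian motion killed on leaving $D$, possibly time-changed by a positive continuous density. Fix a closed disk $\Delta\subset D$. Normalize so that its complement is $\mathbb D$, and put $G=D\cap\mathbb D$.

A **planar extension** of $W$ is a conservative continuous Borel strong Markov process $Y$ with the following properties.

* Its state space contains $D$ as an open subset and is homeomorphic to a Borel subset of the sphere.
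* Killed on leaving $D$, it is $W$.
* It spends zero time outside $D$.
* It reaches $\Delta$ almost surely from every point.

The state space need not be the Euclidean closure of $D$. We assume neither symmetry nor the Feller property, and $D$ may be infinitely connected.

By the Schoenflies theorem, we may embed the state space in the sphere so that $\Delta$ is fixed pointwise. Then $Y$, stopped on reaching $\Delta$, is a diffusion in the sense of Section 1. Let $F$ be its scale and put $h=F|_G$. Let $A$ be the occupation matrix of $F(Y)$ when $Y_0$ is uniform on $G$.

Call a pair $(h,A)$ **admissible** if:

1. $h:G\to\mathbb D$ is a harmonic diffeomorphism onto its image and extends continuously to the identity on $\mathbb T$;
2. $A\in\mathcal A(\mu_h)$, where $\mu_h$ is the image under $h$ of normalized area on $G$;
3. $A$ is carried by $K=\overline{h(G)}$, and on $h(G)$ it is a scalar measure times $(Dh\,Dh^T)\circ h^{-1}$.

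**Theorem E.**

1. *The pair $(h,A)$ of a planar extension is admissible. Two planar extensions with the same pair have the same transition function on $D$.*
2. *For every admissible pair there is a unique unit-speed martingale diffusion $Z$ on $K$ with occupation matrix $A$ for the initial law $\mu_h$. While $Z$ is in $h(G)$, the process $h^{-1}(Z)$ is a time change of $W$.*

In (2), restoring the clock of $W$ gives an extension stopped at $\Delta$, with zero time on the boundary, whenever that clock is finite and strictly increasing along $Z$. Otherwise the continuation requires a further time change or spends time on the boundary.

For example, let $D=\{|z|>\rho\}\cup\{\infty\}$ with $0<\rho<1$, and consider
$$h(z)=\frac{z+\kappa\rho^2/\bar z}{1+\kappa\rho^2}.$$
Normal reflection gives $\kappa=1$. Collapsing the boundary to one point gives $\kappa=-1$. Reflection with tangential diffusion gives the intermediate values.

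*Proof.* (1) The map $h$ is harmonic on the connected set $G$ and has the required boundary values. We show that $Dh$ is invertible by Kneser's argument.

If not, some nonconstant harmonic function $n\cdot h$ has a critical point $x\in G$. Put $c=n\cdot h(x)$. Near $x$ there are four consecutive sectors on which $n\cdot h-c$ has signs $+,-,+,-$. By Lemma 2.1, each sector is joined to $\mathbb T$ by a good path on which $n\cdot F-c$ keeps its sign.

Join the two positive sectors through the arc $\{\xi\in\mathbb T:n\cdot\xi>c\}$, and also through $x$. We get a loop whose winding numbers about nearby points of the two negative sectors differ by one. But both points are joined to $\mathbb T$, and so to infinity, without meeting the loop. This is a contradiction.

Thus $h$ is a local diffeomorphism. Suppose $F(y)=h(x)$, where $x\in G$ and $y\ne x$ is any state. Take a small loop $\delta$ with winding number $\pm1$ about $x$ and $0$ about $y$, such that $F\delta$ avoids $h(x)$. By Lemma 2.2, both numbers equal the winding number of $F\delta$ about $h(x)$, which is impossible. So $h$ is injective and $F^{-1}(h(G))=G$.

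Since $Y$ spends zero time outside $D$, the continuous process $F(Y)$ stays in $K$. Admissibility now follows from Itô's formula.

We have $\operatorname{supp}\mu_h=K$. By Theorem A, Proposition 5.2 and Lemma 4.2(2), the pair $(h,A)$ determines the law of $Z$ from every point of $K$. On $G$ we have $dC_t=q(Y_t)\,dt$, where $q>0$ is determined by $h$ and $W$. Hence, before $Y$ reaches $\Delta$,
$$t=\int_0^{C_t}\frac{1_{h(G)}(Z_s)}{q(h^{-1}(Z_s))}\,ds .$$
This recovers the clock from $Z$. It therefore recovers the stopped process at all times when it is in $D$. Apply the strong Markov property at successive visits to $\Delta$ and exits from a slightly larger disk in $D$. This determines the whole transition function.

(2) Proposition 5.4 gives $Q\in\mathfrak M$ with occupation matrix $A$. Since $A$ is carried by the closed set $K\supset\mathbb T$, the process stays in $K$ from $\mu_h$-almost every point. By the Feller property, it does so from every point of $K$. Uniqueness follows from Theorem A, Proposition 5.2 and Lemma 4.2(2).

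Let $B_0\Subset h(G)$ be a disk. By Remark 5.3, $Z$ and the unit-speed time change of $h(W)$ have the same exit laws from all disks compactly contained in $B_0$. By Lemma 4.2(2), applied in $B_0$, they have the same law until they leave $B_0$. ∎
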